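\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{construction}[thm]{Construction}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\hT}{\widehat{T}}
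\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\perf}{\mathrm{perf}}

\title[Abelian schemes over local models]{Abelian schemes over local models and the N\'eron property of Shimura varieties with parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grothendieck proved that an abelian scheme on a dense open subset of a normal scheme of characteristic $0$ extends whenever its $\ell$-adic Tate module does. This fails in mixed characteristic, even over regular bases. We prove it over the local models of Shimura varieties, at any parahoric level, for groups which split over an unramified extension. We assume $p\geq 3$ in type $A$ and $p\geq 5$ in the other classical types. Without any assumption on the Tate module, the moduli map extends to the Satake compactification. As a consequence, the corresponding integral models of Shimura varieties of abelian type are characterized by Milne's extension property, as they are at hyperspecial level.
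\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a family of abelian varieties degenerates over a base of dimension at least $2$, its limit at a boundary point may depend on the direction of approach. In characteristic $0$, two classical theorems exclude this. An abelian scheme on a dense open subset of a normal scheme extends if its $\ell$-adic Tate module extends (\cite[\S 4]{gro66}). On a regular scheme, semi-abelian reduction at the generic points of a normal crossings divisor propagates to the whole divisor (\cite[V.6.7]{fc90}). Starting from such a semi-abelian extension over a regular base, in any characteristic, Inoue \cite{ino25} constructs a log $p$-divisible group; compactified Shimura varieties of hyperspecial level are among his examples. This paper concerns the prior question of whether the limits exist, for the singular bases of mixed characteristic which occur at parahoric level.

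Consider first the smooth case. Let $k=\overline{\mathbb{F}}_{p}$ and $W=W(k)$. Vasiu and Zink \cite{vz10} showed that Grothendieck's theorem holds over smooth $W$-schemes. This underlies the definition of integral canonical models at hyperspecial level (\cite{mil92,moo98}). The model has a N\'eron extension property for smooth test schemes, and it is itself smooth, so it is determined by its generic fiber. At parahoric level the models of Kisin, Pappas and Zhou \cite{kp18,kpz24} have the singularities of local models, which are seldom regular. The introduction of \cite{pap23} names these singularities as the obstacle to a simple characterization. Our goal is to show that local models are nevertheless legitimate test schemes.

For a split reductive group $H$, let $h(H)$ be the least common multiple of the coefficients of the highest roots of its simple factors. It equals $1$ in type $A$, $2$ in types $B,C,D$, $6$ in type $E_{6}$, and $12$ in type $E_{7}$. A \emph{pair} $(X,U)$ is a normal flat $W$-scheme $X$ of finite type with a dense open subset $U\subset X[1/p]$.

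\begin{dfn}\label{def type}
A pair $(X,U)$ is \emph{of local model type} if, \'etale locally on $X$, there is a smooth morphism $X\to M\times_{W}Y$ such that:
\begin{itemize}
\item $M$ is the Pappas--Zhu local model attached to a split reductive group $H$ with simply connected derived group and $h(H)\leq p-2$, a minuscule cocharacter, and any parahoric subgroup;
\item $Y$ is a normal affine toric scheme over $W$, and $U$ is the part of $X[1/p]$ lying over the open torus of $Y$.
\end{itemize}
\end{dfn}

Smooth and semi-stable $W$-schemes are the simplest examples. For $n\geq 3$ prime to $p$, let $\cA_{g,n}$ be the moduli scheme over $W$ of principally polarized abelian varieties with level-$n$ structure, and $\cA^{*}_{g,n}$ its Satake compactification.

\begin{mainthm}[Theorem \ref{thm satake}]\label{mainA}
Let $(X,U)$ be of local model type. Then every $W$-morphism $U\to \cA_{g,n}$ extends uniquely to a morphism $X\to \cA^{*}_{g,n}$.
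\end{mainthm}

Thus the toric rank and the abelian part of the semi-abelian reduction along a trait depend only on the center of the trait in $X$.

\begin{mainthm}[Theorem \ref{thm NOS}]\label{mainB}
Let $(X,U)$ be of local model type, $A$ an abelian scheme over a dense open subset of $X$, and $\ell\neq p$ a prime. Then $A$ extends to an abelian scheme over $X$ if and only if $T_{\ell}A$ extends to a lisse sheaf on $X$.
\end{mainthm}

Now let $(G,\mathcal{X})$ be a Shimura datum of abelian type such that $G_{\bQ_{p}}$ splits over an unramified extension. Assume that $p\geq 5$, or that $p=3$ and $G^{\mathrm{ad}}$ is of type $A$. Let $E$ be the completion of the reflex field at a place above $p$, and fix $\cO_{E}\subset W$. Fix a parahoric subgroup $K_{p}$. For $K=K_{p}K^{p}$ with $K^{p}$ sufficiently small, let $\sS_{K}$ be the $\cO_{E}$-model of $\Sh_{K}$ constructed in \cite{kpz24}. A \emph{test scheme} is a separated $\cO_{E}$-scheme $X$ of finite type such that $(X_{W},X_{W}[1/p])$ is of local model type. Each $\sS_{K}$ is a test scheme.

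\begin{mainthm}[\S\ref{sec shimura}]\label{mainC}\leavevmode
\begin{enumerate}
\item Let $X$ be a test scheme. An $E$-morphism $X[1/p]\to \Sh_{K}$ extends to $X\to \sS_{K}$ if and only if the pullbacks of all the covers $\Sh_{K_{p}K'^{p}}\to \Sh_{K}$ extend to finite \'etale covers of $X$.
\item Let $(\sS'_{K})_{K^{p}}$ be any system of test schemes with finite \'etale transition maps and generic fiber $(\Sh_{K})_{K^{p}}$. Then the identity extends to morphisms $\sS'_{K}\to \sS_{K}$. They are isomorphisms if the system $(\sS'_{K})$ also satisfies (1).
\end{enumerate}
\end{mainthm}

Parahoric integral models have been characterized before, by Pappas \cite{pap23} in terms of displays and by Pappas--Rapoport \cite{pr24} in terms of $p$-adic shtukas. A mapping property based on the latter is indicated in \cite[Remark 1.1.7]{my26}. These approaches use a $p$-adic object on the model which extends the local system at $p$. Theorem \ref{mainC} imposes no condition on that local system. Moreover, the singularities of $X$ or $\sS'_{K}$ may come from a group unrelated to $G$.

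\begin{rem}\leavevmode
\begin{enumerate}
\item Some bound on $p$ is needed. By the example of Raynaud and Gabber (\cite[Theorem 28]{vz10}), Grothendieck's theorem fails over $W[[x,y]]/(p-(xy)^{p-1})$. For $p=2$ this is a completed local ring of the Iwahori local model of $\mathrm{GL}_{2}$.
\item Theorem \ref{mainB} is not a consequence of the base being normal and Cohen--Macaulay with reduced special fiber. Take a quaternionic Shimura curve with \v{C}erednik--Drinfeld reduction and small level away from $p$, and contract one of the projective lines in its special fiber (\cite[\S 6.7]{blr90}). The resulting surface has these three properties. The Tate module of the universal abelian surface descends to it, since a line is simply connected. The abelian surface does not descend, since its moduli map is finite.
\end{enumerate}
\end{rem}

We do not settle the following.

\begin{ques}
Does the abelian scheme in Theorem \ref{mainA} extend to a semi-abelian scheme over $X$? Do the theorems hold for $p=3$ in types $B,C,D$, and for which ramified groups do they hold?
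\end{ques}

The three theorems are deduced from a statement which does not mention abelian varieties. Call a pair $(X,U)$ \emph{mild} if $X$ is regular, $X\setminus U$ is a normal crossings divisor, and $p$ vanishes to order at most $p-2$ along each component. Given a pair $(X,U)$ and a projective morphism $Z\to X$, call a section $s\colon U\to Z$ \emph{admissible} if $s\circ q$ extends to $X'$ for every morphism of pairs $q\colon (X',U')\to (X,U)$ with mild source.

\begin{mainthm}[\S\ref{sec transfer}]\label{mainD}
If $(X,U)$ is of local model type, then every admissible section extends to $X$.
\end{mainthm}

Here is the idea of the proof, which uses no resolution of $M$. The local model is the fiber at $u=p$ of a family over $W[u]$ on which a maximal torus of $H$ and the loop rotation act. In a transversal slice to a Schubert cell, the closure of a general orbit gives a toric scheme $S$ mapping to $M$. The multiplicities of its special fiber divide $h(H)$, so an admissible section extends along $S$. Usually $S$ has much smaller dimension than the slice. The main point (Proposition \ref{key}) is that $S$ still meets every non-empty effective Cartier divisor on the punctured special fiber of the slice. Applied to the pullback of a hyperplane section of $Z$, this forces the section to extend.

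In Section \ref{sec2} we treat toric schemes. In Section \ref{sec3} we show that morphisms to $\cA_{g,n}$ give admissible sections. Section \ref{sec4} contains the geometry of local models, and Section \ref{sec5} the proofs of the main theorems.

\subsection*{Notation and conventions}\leavevmode
\begin{itemize}
\item The prime $p$ is odd, and $\ell$ denotes a prime different from $p$.
\item A morphism of pairs is a $W$-morphism $q\colon X'\to X$ with $q(U')\subset U$.
\item If $Z$ is a local scheme or a cone, $\dot{Z}$ is the complement of its closed point or vertex.
\item The Hodge line bundle $\omega$ is ample on $\cA^{*}_{g,n}$ (\cite[V.2]{fc90}).
\item Homomorphisms of abelian schemes over a normal noetherian scheme extend uniquely from dense open subsets (\cite[I.2.7]{fc90}). We use this freely, in particular to extend polarizations.
\end{itemize}

\section{Preliminaries on rational sections and toric schemes}\label{sec2}

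\subsection{Rational sections}

Let $X$ be a normal integral noetherian affine scheme, $Z\to X$ a projective morphism, and $L$ an ample line bundle on $Z$. A \emph{form} is a section $f$ of a positive power of $L$. Its non-vanishing locus $Z_{f}$ is affine, and every finite subset of $Z$ lies in some $Z_{f}$.

Let $s$ be a rational section of $Z\to X$. Its domain $V$ contains all points of codimension $1$. We consider morphisms $q\colon X'\to X$ with $X'$ reduced and $q^{-1}(V)$ dense. An extension $s'\colon X'\to Z$ of the rational map $s\circ q$ is then unique, and it agrees with $s\circ q$ on all of $q^{-1}(V)$.

\begin{lem}\label{criterion}
A point $x\in X$ lies in $V$ in each of the following cases.
\begin{enumerate}
\item For some form $f$, the section $s^{*}f$ has no zero on $V\cap \Spec \cO_{X,x}$.
\item There is an extension $s'$ for a proper surjective $q$, and $s'(q^{-1}(x))$ is finite.
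\item There is an extension $s'$ over a normal local ring faithfully flat over $\cO_{X,x}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), after shrinking $X$ around $x$, the section $s$ maps $V$ into the affine scheme $Z_{f}$, and $\Gamma(V,\cO)=\Gamma(X,\cO)$. In case (2), choose $f$ with $s'(q^{-1}(x))\subset Z_{f}$. The zero locus of $s'^{*}f$ has closed image not containing $x$, so (1) applies. In case (3), choose $f$ not vanishing at the image of the closed point and apply (1).
\end{proof}

\subsection{Toric schemes}

Let $P$ be a finitely generated saturated monoid with $P^{\mathrm{gp}}$ torsion free, and let $\delta\in P$ be a non-unit. Put
\[
S(P,\delta)=\Spec W[P]/(e^{\delta}-p).
\]
Its \emph{interior} is the locus where all $e^{a}$, $a\in P$, are invertible. Let $\rho_{1},\dots,\rho_{r}\colon P^{\mathrm{gp}}\to \bZ$ be the primitive functionals defining the facets of $P$. We call the integers $m_{i}=\rho_{i}(\delta)\geq 0$ the \emph{multiplicities} of $(P,\delta)$.

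\begin{prop}\label{toric}
Assume that all $m_{i}\leq p-2$. Let $X$ be smooth over $S=S(P,\delta)$, and let $U$ be the preimage of the interior. Then $(X,U)$ is a pair, and every admissible section over $U$ extends to $X$.
\end{prop}

\begin{proof}
We use Cox's quotient construction \cite{cox95}. Write $P=P_{0}\oplus P^{\times}$, and embed $P$ in $\widetilde{P}=\bN^{r}\oplus P^{\times}$ by means of the $\rho_{i}$. Then $W[P]$ is the part of degree $0$ of $W[\widetilde{P}]$ for the grading by $\Lambda=\widetilde{P}^{\mathrm{gp}}/P^{\mathrm{gp}}$. The scheme
\[
\widetilde{S}=S(\widetilde{P},\delta)=\Spec W[P^{\times}][x_{1},\dots,x_{r}]/(x_{1}^{m_{1}}\cdots x_{r}^{m_{r}}-p)
\]
and its interior form a mild pair. The ring $\cO(S)$ is a direct summand of $\cO(\widetilde{S})$, so $S$ is normal and flat over $W$, and $\widetilde{S}\to S$ is surjective.

We may assume that $X$ is affine and connected. An admissible section extends to a morphism $\tilde{s}$ on $\widetilde{X}=X\times_{S}\widetilde{S}$. The diagonalizable group with character group $\Lambda$ is flat, and $\tilde{s}$ is invariant under it over the interior, hence everywhere. So for each form $f$, the ideal $J$ of the zero scheme of $\tilde{s}^{*}f$ is homogeneous.

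Let $x\in X$. The ring of the fiber $\widetilde{X}_{x}$ has the field $\kappa(x)$ as its part of degree $0$, so it has a largest proper homogeneous ideal. Take a point $\tilde{x}$ where this ideal vanishes, and a form $f$ not vanishing at $\tilde{s}(\tilde{x})$. Then $J$ generates the unit ideal on $\widetilde{X}_{x}$. Hence its part of degree $0$ contains a function not vanishing at $x$. Now Lemma \ref{criterion}(1) applies.
\end{proof}

\section{Degeneration of abelian schemes over regular bases}\label{sec3}

This section is preparatory. We reduce to $p$-divisible groups as in \cite[V.6]{fc90} and \cite[Proposition 4.1]{vas04}. The count of lengths below adapts an idea of \cite{vz10}.

\begin{lem}\label{length}
Let $B=\kappa[[x_{1},\dots,x_{d}]]$, where $\kappa$ is a perfect field of characteristic $p$ and $d\geq 3$. Let $\zeta=\prod x_{i}^{m_{i}}$ with all $m_{i}\leq p-2$, and let $F$ be the Frobenius. Let $\cE$ be a vector bundle on the punctured spectrum of $B$ such that multiplication by $\zeta$ on $F^{*}\cE$ factors through $\cE$. Then $\cE$ is trivial.
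\end{lem}

\begin{proof}
For $1\leq i\leq d-2$, the module $C=H^{i}(\cE)$ has finite length, say $c$. Since $F$ is flat, $H^{i}(F^{*}\cE)=F^{*}C$ has a filtration with $c$ graded pieces isomorphic to $B/(x_{1}^{p},\dots,x_{d}^{p})$. On each piece the image of $\zeta$ has length $\prod(p-m_{i})\geq 2$. Therefore $\zeta F^{*}C$ has length at least $2c$. It has length at most $c$, because $\zeta$ factors through $C$. Thus $C=0$. The finite $B$-module $\Gamma(\cE)$ then has depth $d$, so it is free.
\end{proof}

\begin{prop}\label{purity}
Let $X$ be a regular noetherian flat $W$-scheme such that $\operatorname{div}(p)$ has normal crossings support and multiplicities at most $p-2$. Let $V\subset X$ be open with complement of codimension at least $2$. Then every morphism $V\to \cA_{g,n}$ extends to $X\to \cA_{g,n}$.
\end{prop}

\begin{proof}
Localize at a generic point of the locus where the map to $\cA_{g,n}$ is undefined. By Lemma \ref{criterion}(3), we may assume that $X=\Spec R$ is complete local of dimension $d\geq 2$ with algebraically closed residue field $\kappa$, and that $V=\dot{X}$. Let $A$ be the abelian scheme over $V$. If $\kappa$ has characteristic $0$, we conclude by Zariski--Nagata purity and Grothendieck's theorem. Otherwise we can absorb a unit into a parameter, since the non-zero multiplicities are prime to $p$, and write
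\[
R=\fS/(p-\zeta),\qquad \fS=W(\kappa)[[x_{1},\dots,x_{d}]],\qquad \zeta=\prod x_{i}^{m_{i}},\qquad m_{1}>0.
\]
For $d=2$, \cite[Theorem 3]{vz10} says that abelian schemes extend from $\dot{X}$ to $X$ whenever $\zeta\notin (p,x_{1}^{p},x_{2}^{p},x_{1}^{p-1}x_{2}^{p-1})$. This condition holds, so we assume $d\geq 3$.

\emph{Step 1: a Frobenius module on the punctured spectrum.}
With $\varphi(x_{i})=x_{i}^{p}$ and $e=p-\zeta$, the pair $(\fS,(e))$ is a bounded prism. For $\emptyset\neq J\subset\{1,\dots,d\}$, put $x_{J}=\prod_{i\in J}x_{i}$, and let $\fS_{J}$ be the $(p,e)$-adic completion of $\fS[1/x_{J}]$. Let $\cE_{J}$ be the first prismatic cohomology of $A$ over $\fS_{J}$. It is finite projective and compatible with base change of prisms (\cite[\S 4.5]{alb23}). There are natural maps $\varphi^{*}\cE_{J}\rightleftarrows \cE_{J}$ whose composites are $e$ (\cite[Theorem 1.8(6)]{bs22}).

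For a bounded prism $(B,I)$, \'etale $\varphi$-modules over $B[1/I]^{\wedge}_{p}$ are naturally equivalent to $\bZ_{p}$-local systems on $(B_{\perf}/I)[1/p]$ (\cite[\S 3]{bs23}). Under this equivalence, $\cE_{J}[1/e]^{\wedge}_{p}$ corresponds to the dual of $T_{p}A$, by the \'etale comparison theorem \cite[Theorem 1.8(4)]{bs22}. As $T_{p}A$ is defined on all of $\Spec R[1/p]$, these modules are compatibly obtained by base change from one \'etale $\varphi$-module over $\fS[1/e]^{\wedge}_{p}$.

Formal gluing along $e=0$ therefore gives compatible vector bundles $\cE^{(a)}$ on the punctured spectra of the rings $\fS/p^{a}$. They carry maps $\varphi^{*}\cE^{(a)}\rightleftarrows\cE^{(a)}$ whose composites are $e$. By Lemma \ref{length}, $\cE^{(1)}$ is trivial. Since $d\geq 3$, the group $H^{1}(\cO)$ of the punctured spectrum of $\fS/p$ vanishes, so a basis lifts successively to all $\cE^{(a)}$. In these bases the two maps have coefficients in $\fS$. We obtain a finite free $\fS$-module $\cE$, with maps $\varphi^{*}\cE\rightleftarrows\cE$, which induces all the $\cE_{J}$.

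\emph{Step 2: restriction to a component of the special fiber.}
Let $R_{1}=R/(x_{1})=\kappa[[x_{2},\dots,x_{d}]]$ and $D=\Spec R_{1}$. Consider the map of prisms $\fS\to W(R_{1,\perf})$ given by $x_{1}\mapsto 0$ and $x_{i}\mapsto[x_{i}]$ for $i>1$. It sends $e$ to $p$, so the base change of $\varphi^{*}\cE$ is a Dieudonn\'e module over $R_{1,\perf}$. By the crystalline comparison theorem \cite[Theorem 1.8(1)]{bs22}, its restriction to $\dot{D}_{\perf}$ is the Dieudonn\'e module of $A[p^{\infty}]$.

Over a perfect ring, $p$-divisible groups are classified by their Dieudonn\'e modules (Gabber; see \cite[Theorem 6.4]{lau13}). So $A[p^{\infty}]$ extends from $\dot{D}_{\perf}$ to $D_{\perf}$. Now $R_{1}\to R_{1,\perf}$ is faithfully flat and $\dim D\geq 2$. By flat base change, the $R_{1}$-modules $\Gamma(A[p^{a}]|_{\dot{D}},\cO)$ are finite free. They define a $p$-divisible group $\Gamma$ over $D$ extending $A[p^{\infty}]|_{\dot{D}}$, as can be checked over $D_{\perf}$.

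\emph{Step 3: extension of the moduli map.}
Let $D'$ be the normalization of the closure of the graph of $\dot{D}\to\cA^{*}_{g,n}$. We use two results of de Jong over discrete valuation rings of characteristic $p$ (\cite[Corollary 1.2 and 2.5]{dj98}): homomorphisms of $p$-divisible groups extend from the generic fiber, and an abelian variety has good reduction if its $p$-divisible group does. By the second, $D'$ maps into $\cA_{g,n}$. By the first and normality, the $p$-divisible group of the resulting abelian scheme is $\Gamma_{D'}$. Thus $\omega$ is trivial on $D'$. It is also ample, so $D'\to D$ is finite and $D'=D$.

Choose a form $f$ not vanishing at the image of the closed point of $D$. Its zero locus on $\dot{X}$ misses $\dot{D}$. If this locus were non-empty, its closure would meet $D$ in dimension at least $d-2\geq 1$. So it is empty, and the map extends to $X\to \cA^{*}_{g,n}$ by Lemma \ref{criterion}(1). The closed point maps into $\cA_{g,n}$, because it lies on $D$.
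\end{proof}

\begin{prop}\label{mild satake}
If $(X,U)$ is mild, every morphism $U\to\cA_{g,n}$ extends to $X\to\cA^{*}_{g,n}$.
\end{prop}

\begin{proof}
The maps between Satake compactifications of different levels are finite, so we may assume that $n$ is a power of a prime $\ell$. By Lemma \ref{criterion}(3), we may replace $X$ by the spectrum of a complete regular local ring with algebraically closed residue field $\kappa$.

Let $A$ be the abelian scheme over $U$. The group $\pi_{1}(U)$ acts on $T_{\ell}A$ through a pro-$\ell$ group. By Abhyankar's lemma this group is abelian and is generated by the inertia groups of the boundary components. These act unipotently by Raynaud's criterion (\cite[IX.4.7]{sga7}). Hence the whole action is unipotent.

Let $X'$ be the normalized closure of the graph of the map from $U$ to a projective toroidal compactification of $\cA_{g,n}$. Then $X'\to X$ is projective and birational, with connected closed fiber $X'_{0}$, and $A$ extends to a semi-abelian scheme $A'$ over $X'$.

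We claim that the toric rank of $A'$ is constant on $X'_{0}$. It suffices to check this on a smooth projective connected curve $C$ over $\kappa$ which normalizes a curve in $X'_{0}$. Let $\eta$ be its generic point, and $B_{\eta}$ the abelian part of $A'_{\eta}$. Lifting torsion points to the strict henselization of $X'$ at $\eta$ embeds $T_{\ell}A'_{\eta}$ into $T_{\ell}A$, equivariantly for the decomposition group. So the Galois group of $\kappa(C)$ acts unipotently on $T_{\ell}B_{\eta}$. The geometric monodromy of a smooth proper family is semisimple (\cite[Corollaire 3.4.13]{del80}). Hence this action is trivial, and $B_{\eta}$ has good reduction everywhere on $C$. The torus part of $A'_{\eta}$ extends to a closed subtorus of $A'_{C}$ (\cite[I.2.9]{fc90}). The quotient is a semi-abelian model of $B_{\eta}$, hence an abelian scheme. This proves the claim.

It follows that the formal completion of $A'$ along $X'_{0}$ is an extension of a formal abelian scheme by a formal torus, and that the principal polarization of $A$ induces one on the abelian part (\cite[I.2.11, II.1, II.2]{fc90}). By Grothendieck's existence theorem, the abelian part comes from a principally polarized abelian scheme $B$ over $X'$.

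The map $X'\to X$ is an isomorphism over an open subset whose complement has codimension at least $2$. Over this subset $B[n]$ is constant, by Zariski--Nagata purity. Proposition \ref{purity} shows that $B$ is pulled back from $X$. Hence $\omega_{A'}^{\otimes 2}\cong\omega_{B}^{\otimes 2}$ is trivial on $X'_{0}$. So $X'_{0}$ has finite image in $\cA^{*}_{g,n}\otimes\kappa$, and Lemma \ref{criterion}(2) applies.
\end{proof}

\section{Torus orbits in local models}\label{sec4}

\subsection{The family over $W[u]$}

Let $H$ be a split reductive group over $W$ with simply connected derived group, $T$ a split maximal torus, and $\mu$ a minuscule cocharacter. Put $\hT=T\times\bG_{m}$, and let $\delta$ be the standard character of the second factor. An \emph{affine root} is an element $\alpha+n\delta$ with $\alpha$ a root and $n\in\bZ$. We view it both as a character of $\hT$ and as an affine function on the apartment of $H^{\mathrm{ad}}$, where $\delta=1$. Fix an alcove $\ba$ and a facet $\bff$ in its closure. We write $|w|$ for the length of an element of the Iwahori--Weyl group, and $\Adm$ for the $\mu$-admissible set.

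Pappas and Zhu \cite{pz13} attach to $\bff$ a smooth affine group scheme over $W[u]$, and an ind-projective affine Grassmannian $\mathrm{Gr}_{\bff}\to\Spec W[u]$. Over $u\neq0$ it is the constant family whose fiber is the affine Grassmannian of $H$. Over $u=0$ it is the partial affine flag variety $\mathrm{Fl}_{\bff}$. The torus $\hT$ acts on $\mathrm{Gr}_{\bff}$, with the second factor acting by loop rotation, and the function $u$ has weight $\delta$.

Let $\cM_{\bff}\subset\mathrm{Gr}_{\bff}$ be the closure of $(H/P_{\mu})\times\bG_{m}$. The local model $M_{\bff}$ is the closure of $(H/P_{\mu})_{W[1/p]}$ in the fiber over $u=p$. It is normal, and its special fiber is the reduced union of the Schubert varieties indexed by the conjugates of $\mu$ (\cite[Theorems 9.1 and 9.3]{pz13}). For $\bff=\ba$ this is the union of the Iwahori orbits $O_{w}$ with $w\in\Adm$. Their closures $\overline{O}_{w}$ are normal (\cite{fal03}).

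\begin{lem}\label{flat}
The scheme $\cM_{\bff}$ is flat over $W[u]$, and its fiber over $u=p$ is $M_{\bff}$. Both $\cM_{\bff}$ and $\cM_{\bff}\otimes k$ are normal and integral.
\end{lem}

\begin{proof}
Away from the closed point $(p,u)$ the family is flat, so it defines a rational section of a projective Hilbert scheme. Consider the flat limit along a discrete valuation of $\operatorname{Frac}W[u]$ centered at $(p,u)$. It contains the translation points $t^{\lambda}$ for $\lambda$ conjugate to $\mu$, since these extend to sections over $W[u]$. It is also stable under the positive loop group. So it contains the special fiber of $M_{\bff}$. The two have the same Hilbert polynomial, so they are equal.

The closure of the graph thus has one point over $(p,u)$, and the section extends by Lemma \ref{criterion}(2). This gives flatness and the description of the fiber over $u=p$. All fibers are geometrically reduced, and those over $u\neq0$ are smooth and geometrically connected. The remaining assertions follow from Serre's criterion.
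\end{proof}

Fix $v\in\Adm$. It defines a $\hT$-fixed $W$-point of $\cM_{\bff}$ over $u=0$. We denote this point and its reduction by $v$. Choose a cocharacter $\xi$ of $\hT$ whose pairing with $\delta$ and the affine roots is a positive multiple of evaluation at a point of $v\bff$. An affine $\hT$-scheme of finite type over $W$ is \emph{conical} if its $\xi$-grading is non-negative and its part of degree $0$ is $W$. A stable open subset which contains the vertex is then the whole scheme.

\begin{lem}\label{chart}
The point $v$ is the vertex of a conical open subscheme $\Omega_{\bff}\subset\cM_{\bff}$. The ring $\cO(\Omega_{\bff})$ is generated by eigenfunctions whose weights are positive multiples of $\delta$ or affine roots positive on $v\bff$, and each affine root occurs at most once.
\end{lem}

\begin{proof}
Since $\cM_{\bff}$ is normal, $v$ has a $\hT$-stable affine open neighborhood $\Omega_{\bff}$ (\cite{sum75}). The tangent space of $\mathrm{Fl}_{\bff}$ at $v$ is the quotient of the loop algebra by the parahoric subalgebra of $v\bff$. So the cotangent space of $\Omega_{\bff}\otimes k$ at $v$ has weights as in the statement.

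Lift a basis of eigenvectors to eigenfunctions in the ideal $I$ of the section $v$. They generate $I/I^{2}$, so $I^{a}/I^{a+1}$ lives in $\xi$-degrees at least $a$. As $\bigcap I^{a}=0$, an eigenfunction in $I^{a}$ of degree less than $a$ is zero. Hence the chosen functions generate the ring.
\end{proof}

\subsection{Transversal slices}

In the rest of this section, $\bff=\ba$ and $\Omega=\Omega_{\ba}$. We need the slices of Kazhdan and Lusztig \cite{kl80} in the family $\cM_{\ba}$. Let $U_{v}\cong\bA^{|v|}_{W}$ be the product of the root groups for the affine roots which are positive on $\ba$ and negative on $v\ba$. This group acts on $\cM_{\ba}$ over $W[u]$, and its orbit map at $v$ is an isomorphism onto the Schubert cell of $v$. Since $U_{v}\times\Omega$ is conical, $\Omega$ is stable under $U_{v}$.

By the graded Nakayama lemma, $\cO(\Omega)\to\cO(U_{v}\cdot v)$ is surjective. Lift the coordinates of the cell to eigenfunctions $y=(y_{1},\dots,y_{|v|})$ on $\Omega$, and let $\cN\subset\Omega$ be their zero scheme. The map
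\[
U_{v}\times\Omega\to\bA^{|v|}\times\Omega,\qquad (g,m)\mapsto(y(g^{-1}m),m)
\]
is equivariant and is an isomorphism over the vertex of $\Omega$. So it is an isomorphism, again by the graded Nakayama lemma. Taking the preimage of $\{0\}\times\Omega$, we see that the action gives
\begin{equation}\label{product}
U_{v}\times\cN\xrightarrow{\ \sim\ }\Omega.
\end{equation}
Let $\Psi$ be the set consisting of the positive multiples of $\delta$ and the affine roots positive on both $\ba$ and $v\ba$. Then $\cO(\cN)$ is generated by eigenfunctions with weights in $\Psi$, each affine root occurring at most once. Put
\[
N=\cN|_{u=p},\qquad \overline{N}=\cN\otimes k,\qquad N_{0}=N\otimes k=\overline{N}|_{u=0},\qquad d=\dim N_{0}+1.
\]
From \eqref{product} and Lemma \ref{flat} we read off the following.
\begin{itemize}
\item $N$ and $\overline{N}$ are normal and integral of dimension $d$. The variety $\overline{N}$ is unirational, and $\cN$ is smooth over $W[u^{\pm1}]$.
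\item $N_{0}$ is the union of the $N_{w}=N_{0}\cap\overline{O}_{w}$ for $v\leq w\in\Adm$. Each $N_{w}$ is normal and integral of dimension $|w|-|v|$.
\item The complement in $N_{w}$ of $\partial N_{w}=\bigcup_{v\leq w'<w}N_{w'}$ is $N_{0}\cap O_{w}$, which is affine.
\end{itemize}

\subsection{The closure of a general orbit}

Toric schemes are attached to local models in \cite{pr26}, for the study of $\Gamma_{1}(p)$-level. The ones below are different: they depend on $v$, and they map to the local model.

\begin{construction}\label{orbit}
Choose generators $g_{j}$ of $\cO(\cN)$ as above. By Nakayama's lemma in each degree, we may discard those divisible by $p$. Since $\overline{N}$ is integral, it has a $k$-point at which $u$ and all $g_{j}$ are non-zero. After a loop rotation we have $u=1$ there. Lift this point to $z\in\cN(W)$ with $u(z)=1$.

Let $P$ be the saturation of the monoid generated by the weights of the $g_{j}$, taken in the group they generate. It contains $\delta$ and has no non-zero units. The orbit map of $z$ corresponds to the homomorphism
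\[
\cO(\cN)\to W[P],\qquad g\mapsto g(z)e^{\chi}\quad\text{for $g$ of weight $\chi$}.
\]
It sends $u$ to $e^{\delta}$, and it is finite because the $g_{j}(z)$ are units. Setting $u=p$ gives a finite morphism
\[
S=S(P,\delta)\to N.
\]
Let $\Sigma\subset N_{0}$ be the image of the special fiber of $S$. It is closed and $\hT$-stable.
\end{construction}

\begin{lem}\label{multiplicity}
Let $P'$ be the saturation of a monoid generated by finitely many affine roots and positive multiples of $\delta$. Assume that $\delta$ is a non-unit of $P'$. Then every non-zero multiplicity of $(P',\delta)$ divides $h(H)$.
\end{lem}

\begin{proof}
Let $\rho$ define a facet, with $\rho(\delta)\neq0$. The space $\ker(\rho)_{\bQ}$ is spanned by affine roots and does not contain the constant function $\delta$. So these roots have a common zero in the apartment. Their common zero set is a closed union of facets of the apartment, hence contains a vertex $x$. All affine roots take values in $h(H)^{-1}\bZ$ at a vertex. Thus $h(H)$ times evaluation at $x$ is an integral functional on $P'^{\mathrm{gp}}$ which vanishes on $\ker(\rho)$. It is therefore an integral multiple of $\rho$. Evaluating at $\delta$ gives the claim.
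\end{proof}

\begin{lem}\label{sigma}\leavevmode
\begin{enumerate}
\item If $d\leq3$, then $S\to N$ is surjective. If $d\geq3$, then $\dot{\Sigma}$ is connected.
\item Let $w=s_{\gamma}v\in\Adm$ with $|w|=|v|+1$, where the affine root $\gamma$ is positive on $\ba$. Then $N_{w}$ is an affine line with a coordinate of weight $\gamma$. The root $\gamma$ spans an extremal ray of $P$, and the corresponding curve in $S\otimes k$ maps onto $N_{w}$. In particular, $N_{w}\subset\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $r$ be the rank of $P^{\mathrm{gp}}$. The fiber $\overline{N}|_{u=1}$ has dimension $d-1$ and embeds $T$-equivariantly in $(H/P_{\mu})_{k}$. If $r=1$, it is fixed by $T$, so $d=1$. If $r=2$, it is fixed by the codimension one subtorus in the kernel of some root. The fixed locus of such a subtorus in a flag variety has dimension at most $1$, so $d\leq2$. Hence $r\geq\min(d,3)$.

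Since $\dim S=r$ and $S\to N$ is finite, the first assertion follows. If $r\geq3$, the ample divisor $e^{\delta}=0$ on $\operatorname{Proj}k[P]$ is connected. This gives the second.

(2) The orbit of $v$ under the root group of $-\gamma$ is an affine line in $\Omega\cap\overline{O}_{w}$ with a coordinate of weight $\gamma$. The functions $y_{i}$ vanish on it, because their weights are not positive multiples of $\gamma$. So it lies in $N_{w}$. For the same reason, all $g_{j}$ of weight different from $\gamma$ vanish on it. Hence exactly one $g_{j}$ has weight $\gamma$. The line is the common zero locus in $\overline{N}$ of the other $g_{j}$, and it equals $N_{w}$.

The extremality is a known property of the Bruhat order (cf.~\cite{dye94}), which we check directly. Take a minimal gallery $\bc_{0}=\ba,\dots,\bc_{|w|}=w\ba$. It crosses the wall of $\gamma$ once, say between $\bc_{i}$ and $\bc_{i+1}$. Then
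\[
\bc_{0},\dots,\bc_{i},\ s_{\gamma}\bc_{i+2},\dots,s_{\gamma}\bc_{|w|}
\]
is a gallery from $\ba$ to $v\ba$ of length $|v|$, hence a minimal one. So every element of $\Psi$ is positive on $\bc_{i}$. At a point of the open panel between $\bc_{i}$ and $\bc_{i+1}$, the root $\gamma$ vanishes and all other elements of $\Psi$ are positive. Thus $\gamma$ spans an extremal ray of $P$ containing no other element of $\Psi$. The corresponding curve lies in $e^{\delta}=0$ and maps onto $N_{w}$.
\end{proof}

\subsection{Divisors on a punctured slice}

We use \'etale cohomology with coefficients in $\bQ_{\ell}$ and ignore Tate twists. For a closed $\hT$-stable subset $Z\subset N_{0}$, let $Z^{h}$ be its henselization at $v$. Since $\xi$ contracts $Z$ to $v$, restriction gives
\begin{equation}\label{contraction}
H^{i}(\dot{Z})\xrightarrow{\ \sim\ }H^{i}(\dot{Z}^{h}).
\end{equation}
Indeed, the cohomology of an equivariant complex on a cone is its stalk at the vertex (\cite[Lemma 6]{bra03}), and we apply this to the derived direct image of $\bQ_{\ell}$ from $\dot{Z}$.

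\begin{lem}\label{H1}
If $d\geq4$, then $H^{1}(\dot{N}_{0},\dot{\Sigma})=0$.
\end{lem}

\begin{proof}
Since $\dot{\Sigma}$ is connected, it suffices to show that $H^{1}(\dot{N}_{0})=0$. Let $\Pi$ and $\Pi_{0}$ be the projective spectra of $\cO(\overline{N})$ and $\cO(N_{0})$ for the $\xi$-grading. The variety $\Pi$ is normal, projective and unirational. So its fundamental group is finite, and $H^{1}(\Pi)=0$.

The complement $\Pi\setminus\Pi_{0}$ is the quotient of $\overline{N}|_{u=1}$ by a finite group scheme of roots of unity. The variety $\overline{N}|_{u=1}$ is smooth and affine of dimension $d-1\geq3$. Hence $H^{2}_{c}(\Pi\setminus\Pi_{0})=0$, and so $H^{1}(\Pi_{0})=0$. In the Gysin sequence
\[
H^{1}(\Pi_{0})\to H^{1}(\dot{N}_{0})\to H^{0}(\Pi_{0})\to H^{2}(\Pi_{0}),
\]
the last map is multiplication by an ample class, which is injective.
\end{proof}

\begin{prop}\label{key}
Assume $d\geq4$. Let $f$ be a section of a line bundle $L$ on $\dot{N}_{0}^{h}$. If $f$ has no zero on $\dot{\Sigma}^{h}$, then $f$ has no zero.
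\end{prop}

\begin{proof}
We show by induction on $|w|-|v|$ that $f$ has no zero on $\dot{N}_{w}^{h}$. For $|w|-|v|=1$ this holds by Lemma \ref{sigma}(2).

\emph{The case $|w|-|v|=2$.}
The section $f$ trivializes $L$ along $\dot{\Sigma}^{h}$. By Kummer theory and \eqref{contraction}, this defines a relative Chern class
\[
c\in H^{2}(\dot{N}_{0}^{h},\dot{\Sigma}^{h})=H^{2}(\dot{N}_{0},\dot{\Sigma}).
\]
Let $Z$ be a $\hT$-scheme over $k$ with a closed stable subscheme $Z'$. Pullback by the action, followed by a K\"unneth projection, gives a map
\[
\iota\colon H^{i}(Z,Z')\to H^{1}(\hT)\otimes H^{i-1}(Z,Z')=X^{*}(\hT)\otimes H^{i-1}(Z,Z').
\]
It commutes with restrictions and, up to sign, with connecting maps. By Lemma \ref{H1}, we have $\iota(c)=0$.

A Bruhat interval of length two has exactly two intermediate elements. So $\partial N_{w}$ is the union of two lines $C_{1}$ and $C_{2}$, and both lie in $\Sigma$. Their weights $\gamma_{1}$ and $\gamma_{2}$ are distinct positive affine roots, hence linearly independent. Therefore $\hT$ has a dense orbit in $N_{w}$, and $N_{w}$ is a normal affine toric surface. Such a surface is a finite quotient of $\bA^{2}$, so the class group of $N_{w}^{h}$ is torsion.

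After replacing $L$ and $f$ by a power, we can thus trivialize $L$ on $\dot{N}_{w}^{h}$. Then $f$ becomes a function on $N_{w}^{h}$, by normality. Let $n_{i}$ be its order of vanishing at $v$ on $C_{i}$. Up to sign, the restriction of $c$ to $(\dot{N}_{w},\dot{C}_{1}\sqcup\dot{C}_{2})$ is the image under the connecting map of
\[
(n_{1},n_{2})\in H^{1}(\dot{C}_{1})\oplus H^{1}(\dot{C}_{2})=\bQ_{\ell}^{2}.
\]
The map $\iota$ sends the class of the coordinate of $\dot{C}_{i}$ to $\gamma_{i}\otimes1$, up to a sign independent of $i$. The connecting map embeds
\[
H^{0}(\dot{C}_{1}\sqcup\dot{C}_{2})/H^{0}(\dot{N}_{w})=\bQ_{\ell}^{2}/\bQ_{\ell}(1,1)
\]
into $H^{1}(\dot{N}_{w},\dot{C}_{1}\sqcup\dot{C}_{2})$. So $\iota(c)=0$ implies
\[
n_{1}\gamma_{1}=n_{2}\gamma_{2}.
\]
Hence $n_{1}=n_{2}=0$, and $f$ is a unit on $N_{w}^{h}$.

\emph{The case $|w|-|v|\geq3$.}
Suppose that $f$ has a zero on $\dot{N}_{w}^{h}$. The closure $\Delta$ of its zero locus is a local scheme of dimension at least $2$. By induction, $\dot{\Delta}$ misses $\partial N_{w}$. So $\dot{\Delta}$ is closed in the affine scheme $N_{w}^{h}\setminus\partial N_{w}$. This is a contradiction, since the punctured spectrum of a noetherian local ring of dimension at least $2$ is not affine.
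\end{proof}

\section{The proof of the main theorems}\label{sec5}

\subsection{Extension of admissible sections}\label{sec transfer}

\begin{proof}[Proof of Theorem \ref{mainD}]
The question is \'etale local. So we may assume that $X$ is affine, connected, and \'etale over $M_{\bff}\times Y'$, where $Y'$ is the product of $Y=\Spec W[Q]$ with an affine space. Let $s$ be an admissible section, with domain $V$.

We first record a consequence of Proposition \ref{toric}. Let $P'$ be as in Lemma \ref{multiplicity}, and let $S'=S(P',\delta)\to M_{\bff}$ be a $W$-morphism. Then $X\times_{M_{\bff}}S'$ is smooth over $S(P'\oplus Q,\delta)$, whose multiplicities are at most $h(H)\leq p-2$. The preimage of the interior maps to $U$, and admissibility is preserved by pullback along morphisms of pairs. Hence
\begin{equation}\label{star}
\text{the pullback of $s$ extends to $X\times_{M_{\bff}}S'$.}
\end{equation}
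Likewise $X[1/p]$ is smooth over $Y=S(\bN\oplus Q,(1,0))$, so $V\supset X[1/p]$.

\emph{The Iwahori case.}
Let $\bff=\ba$, and suppose that $V\neq X$. Choose $v\in\Adm$ maximal such that the image of $X\setminus V$ meets $O_{v}$, and choose a closed point $x\notin V$ over $O_{v}$. After composing the map to $M_{\ba}$ with an element of $U_{v}(W)$, we may assume that $x$ maps to $v$. By \eqref{product}, after shrinking $X$, it is \'etale over $N\times Y''$ with $Y''=U_{v}\times Y'$. By the maximality of $v$, the open set $V$ contains the preimage of $N\setminus\{v\}$.

Let $S\to N$ be as in Construction \ref{orbit}, and let $q\colon X_{S}=X\times_{N}S\to X$ be the induced finite morphism. The scheme $X_{S}$ is smooth over $S(P\oplus Q,\delta)$. As in \eqref{star}, $s\circ q$ extends to a morphism $s_{S}$ on $X_{S}$. If $d\leq3$, then $q$ is surjective by Lemma \ref{sigma}(1), and $x\in V$ by Lemma \ref{criterion}(2). So $d\geq4$.

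Choose a form $f$ not vanishing on the finite set $s_{S}(q^{-1}(x))$. After shrinking $X$, the section $s^{*}f$ has no zero on $V\cap q(X_{S})$. Let $\Delta\subset X$ be the closure of its zero locus in $V$. By Lemma \ref{criterion}(1) we have $x\in\Delta$, and every component of $\Delta$ has codimension at most $1$.

Let $b\in Y''(k)$ be the image of $x$. The fiber $X_{b}$ is \'etale over $N_{0}$, so its henselization at $x$ is $N_{0}^{h}$. We have
\[
\dim_{x}(\Delta\cap X_{b})\ \geq\ (\dim\cO_{X,x}-1)-\dim\cO_{Y'',b}\ =\ d-2\ >\ 0.
\]
Now $\dot{N}_{0}^{h}$ maps into $V$, and $\dot{\Sigma}^{h}$ maps into $V\cap q(X_{S})$. So $s^{*}f$ has a zero on $\dot{N}_{0}^{h}$ but none on $\dot{\Sigma}^{h}$. This contradicts Proposition \ref{key}.

\emph{The general case.}
The natural map $\pi\colon\cM_{\ba}\to\cM_{\bff}$ is proper and equivariant, and it is an isomorphism over $u\neq0$. By the Iwahori case, $s$ extends to a morphism $s_{\ba}$ on $X_{\ba}=X\times_{M_{\bff}}M_{\ba}$. Let $x$ be a closed point of the special fiber of $X$. By Lemma \ref{criterion}(2), it suffices to show that $s_{\ba}$ has finite image on the fiber $\Phi$ of $X_{\ba}$ over $x$.

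After a translation, $x$ maps to a fixed point $v$, where $v$ has minimal length in its coset modulo the Weyl group of $\bff$. The fiber of $\mathrm{Fl}_{\ba}\to\mathrm{Fl}_{\bff}$ over $v$ is a flag variety, and $\Phi$ is a union of its Schubert varieties. The zero-dimensional one is $v$, so $v\in\Adm$. The one-dimensional ones generate the Chow group of curves on $\Phi$. They are the closures of lines $N_{w}$ with $w=s_{\gamma}v$ as in Lemma \ref{sigma}(2), where $\gamma$ vanishes on $v\bff$. If $s_{\ba}$ contracts each of these lines, then the pullback of an ample line bundle is numerically trivial on $\Phi$, and we are done.

Since $\Omega_{\ba}$ is conical, $\pi$ maps it into $\Omega_{\bff}$. Take $z$, $P$ and $S$ from Construction \ref{orbit}, and take generators of $\cO(\Omega_{\bff})$ as in Lemma \ref{chart}. Let $P'\subset P$ be the saturation of the monoid generated by $\delta$ and the weights of those generators whose value at $\pi(z)$ is non-zero. The orbit map of $\pi(z)$ factors the composite $S\to M_{\ba}\to M_{\bff}$ as
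\[
S\to S'=S(P',\delta)\to M_{\bff}.
\]
Every non-zero element of $P'$ is positive on $v\bff$, so it is not a multiple of $\gamma$. Hence the curve $C\subset S\otimes k$ attached to $\gamma$ is contracted to a point of $S'$.

By \eqref{star} and the uniqueness of extensions, the pullback of $s_{\ba}$ to $X\times_{M_{\bff}}S$ factors through $X\times_{M_{\bff}}S'$. So it is constant on $\{x\}\times C$. As $C$ maps onto $N_{w}$, the morphism $s_{\ba}$ contracts $N_{w}$.
\end{proof}

\subsection{Extension of abelian schemes}

\begin{thm}\label{thm satake}
Let $(X,U)$ be mild or of local model type. Then every $W$-morphism $U\to\cA_{g,n}$ extends uniquely to $X\to\cA^{*}_{g,n}$.
\end{thm}

\begin{proof}
The mild case is Proposition \ref{mild satake}. It shows that the section of $X\times\cA^{*}_{g,n}\to X$ defined by the morphism is admissible. The other case then follows from Theorem \ref{mainD}.
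\end{proof}

\begin{thm}\label{thm NOS}
Let $(X,U)$ be mild or of local model type. An abelian scheme $A$ over a dense open subset of $X$ extends to $X$ if and only if $T_{\ell}A$ extends to a lisse sheaf on $X$.
\end{thm}

\begin{proof}
The condition is clearly necessary, so assume that it holds. By Grothendieck's theorem, $A$ extends over $X[1/p]$. Extensions are unique, and abelian algebraic spaces are schemes (\cite[I.1.9]{fc90}), so we may work \'etale locally. Thus we may assume that $X$ is connected and that $A[\ell^{2}]$ is constant.

By Zarhin's trick, $A'=(A\times A^{\vee})^{4}$ has a principal polarization. By Theorem \ref{thm satake}, its moduli map of level $\ell^{2}$ extends to a map from $X$ to the Satake compactification. Every non-generic point of $X$ is the center of a discrete valuation of the function field. There $A'$ has good reduction, by the N\'eron--Ogg--Shafarevich criterion. So the map avoids the boundary, and $A'$ extends to $X$. The projector of $A'$ onto a factor $A$ extends as well, and its image is an abelian scheme extending $A$.
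\end{proof}

\subsection{Shimura varieties}\label{sec shimura}

We keep the hypotheses of Theorem \ref{mainC}. The models of \cite{kpz24} have the following properties.
\begin{enumerate}
\item[(a)] The transition maps are finite \'etale, and $\sS_{K}$ is \'etale locally isomorphic to its local model.
\item[(b)] For a discrete valuation ring $R$ of mixed characteristic over $\cO_{E}$, every $R[1/p]$-point of $\varprojlim_{K^{p}}\sS_{K}$ extends to an $R$-point.
\item[(c)] Each connected component of $\sS_{K}\otimes W$ has a finite \'etale cover which is finite over a moduli scheme of abelian varieties with a polarization of some degree and a level structure prime to $p$.
\end{enumerate}
Properties (a) and (b) are part of the main theorem of \cite[\S 1.1]{kpz24}. Property (c) holds by construction (\cite[\S 4.6]{kp18}, \cite[\S 7]{kpz24}). Indeed, a component is a free quotient of a component of a model of Hodge type. The auxiliary datum of Hodge type is chosen so that the places above $p$ split in the compositum of the two reflex fields.

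The local model in (a) depends only on the adjoint data (\cite[\S 2]{hpr20}). Over $W$ it is therefore one of the schemes $M_{\bff}$, for a group $H$ with classical simple factors. Our assumption on $p$ gives $h(H)\leq p-2$. So $\sS_{K}$ is a test scheme.

\begin{proof}[Proof of Theorem \ref{mainC}]
(1) The condition is necessary by (a). Conversely, let $s\colon X[1/p]\to\Sh_{K}$ satisfy it. By flat descent we may extend scalars to $W$. By (c), the scheme $\sS=\sS_{K}\otimes W$ is quasi-projective. Let $\overline{\sS}$ be a projective compactification of it.

Let $R$ be a discrete valuation ring of mixed characteristic with a map $\Spec R\to X$. Over the strict henselization of $R$, the pullbacks of the covers $\Sh_{K_{p}K'^{p}}$ are trivial, so they have compatible sections. By (b), $s$ extends to a map $\Spec R\to\sS$.

We show that $s$ is admissible as a section of $X\times\overline{\sS}$. Let $q\colon(X',U')\to(X,X[1/p])$ have mild source. By the previous paragraph, $s\circ q$ extends to a map $V'\to\sS$, where the complement of $V'$ in $X'$ has codimension at least $2$. Pull back the covers in (c) to $V'$. By Zariski--Nagata purity, the result extends to a finite \'etale cover $X''\to X'$.

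The preimage of $V'$ in $X''$ carries a polarized abelian scheme with level structure. Its $\ell$-adic Tate module extends to $X''$, again by purity. By the mild case of Theorem \ref{thm NOS}, the abelian scheme extends to $X''$, together with its polarization and level structure. By the finiteness in (c) and the normality of $X''$, we obtain an extension $X''\to\sS$. It descends to $X'$, so $s$ is admissible.

By Theorem \ref{mainD}, $s$ extends to $X\to\overline{\sS}$. Every point of the special fiber of $X$ is the center of a discrete valuation ring of mixed characteristic. So the image lies in $\sS$.

(2) Applying (1) to $X=\sS'_{K}$ gives $\sS'_{K}\to\sS_{K}$. If $(\sS'_{K})$ satisfies (1), we may apply that property to the test scheme $\sS_{K}$, and we obtain $\sS_{K}\to\sS'_{K}$. Both composites are the identity on generic fibers. By flatness and separatedness, they are the identity.
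\end{proof}

\end{document}
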